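\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ab}{\mathbf A}
\newcommand{\Fb}{\mathbf F}
\newcommand{\ab}{\mathbf a}
\newcommand{\eb}{\mathbf e}
\newcommand{\fb}{\mathbf f}
\newcommand{\gb}{\mathbf g}
\newcommand{\jb}{\mathbf j}
\newcommand{\kb}{\mathbf k}
\newcommand{\mb}{\mathbf m}
\newcommand{\xb}{\boldsymbol\xi}
\newcommand{\h}{\mathfrak h}
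\newcommand{\G}{\mathcal G}
\newcommand{\GL}{\mathcal E_{\kappa,H}}
\newcommand{\Es}{{\rm E}_{\rm g.st}(\kappa,H)}
\newcommand{\av}[1]{\langle #1\rangle_Q}
\numberwithin{equation}{section}

\title[Magnetization and edge currents]{The magnetization curve of bulk superconductivity and the currents along magnetic steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the magnetic field induced by the minimizers of the Ginzburg-Landau functional when the Ginzburg-Landau parameter $\kappa$ is large and the applied field is of order $\kappa$. In two dimensions, for piecewise Lipschitz applied fields bounded away from zero, we prove that the induced and applied fields differ by $O(1/\kappa)$, and that everywhere in the bulk the local average of the difference is given by the derivative of the bulk energy. This is Abrikosov's magnetization curve, obtained with no periodicity assumption. As a consequence, the boundary and the magnetic steps carry net supercurrents that depend only on the bulk energy. We also prove the corresponding law for a large class of three-dimensional samples in a uniform field.
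\end{abstract}

\maketitle

\section{Introduction and Main results}\label{sec:int}

\subsection*{Motivation}
The basic measurement on a Type~II superconductor is its magnetization, the difference between the mean field inside the sample and the applied field. Abrikosov \cite{Ab} computed it for a periodic array of vortices in an infinite sample.

For minimizers in a bounded sample, and fields comparable with the second critical field, the rigorous theory describes other quantities. Sandier and Serfaty \cite{SS02} found the energy and the distribution of $|\psi|^4$, where $\psi$ is the order parameter. Their results were extended to three dimensions by Fournais and Kachmar \cite{FK-cpde}, to smooth variable fields by Attar \cite{At}, and to step fields by Assaad and Kachmar \cite{AK}. The density $|\psi|^2$ was obtained by Helffer and Kachmar \cite{HK}, and the vortices are studied in \cite{CK}. In this theory the magnetization is an error term. To our knowledge, neither its size nor its limit was known, even for a uniform field. (For much weaker fields, see \cite{SS-b}.)

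In this paper we find both. This answers two questions.
\begin{itemize}
\item Do the minimizers follow the magnetization curve of the infinite medium?
\item What current flows along the boundary and along a magnetic step?
\end{itemize}

\subsection*{The functional}
We use the functional of \cite{AK},
\begin{equation}\label{eq:GL}
\GL(\psi,\Ab)=\int_\Omega\Big(|(\nabla-i\kappa H\Ab)\psi|^2-\kappa^2|\psi|^2+\frac{\kappa^2}2|\psi|^4\Big)dx+\kappa^2H^2\int_\Omega|\curl\Ab-B_0|^2dx\,.
\end{equation}
The applied field is $HB_0$ and the induced field is $H\curl\Ab$. The following assumption covers the uniform field $B_0=1$ and the step fields of \cite{AK}.

\begin{assumption}\label{assump}~
\begin{enumerate}
\item $\Omega\subset\R^2$ is a bounded, simply connected domain with $C^4$ boundary\,;
\item $\Gamma\subset\overline\Omega$ is empty or a finite union of compact regular $C^1$ arcs\,;
\item $B_0\in L^\infty(\Omega)$ is locally Lipschitz in $\Omega\setminus\Gamma$, and $\nabla B_0\in L^\infty(\Omega\setminus\Gamma)$\,;
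\item $\inf_{\Omega\setminus\Gamma}|B_0|>0$.
\end{enumerate}
\end{assumption}

We put $\Sigma=\Gamma\cup\partial\Omega$ and denote by $\Es$ the minimum of $\GL$ on $H^1(\Omega;\C)\times H^1(\Omega;\R^2)$. Minimizers are taken in the gauge where $\Ab$ is divergence free and tangent to $\partial\Omega$, and $\Fb$ is the potential in this gauge with $\curl\Fb=B_0$. With a minimizer we associate
\begin{equation}\label{eq:hj}
\h=\kappa H(\curl\Ab-B_0)\,,\qquad \jb={\rm Im}\big(\overline\psi\,(\nabla-i\kappa H\Ab)\psi\big)\,.
\end{equation}
Thus $\h/\kappa$ is the induced field minus the applied field, and $\jb$ is the supercurrent. Varying $\Ab$ gives Amp\`ere's law,
\begin{equation}\label{eq:Amp}
\int_\Omega\jb\cdot\xb\,dx=\int_\Omega\h\,\curl\xb\,dx\qquad\big(\xb\in H^1(\Omega;\R^2)\big)\,.
\end{equation}
Equivalently, $\h\in H^1_0(\Omega)$ and $\jb=(\partial_{2}\h,-\partial_{1}\h)$. So $\h(x)$ is also the total current that crosses a path from $\partial\Omega$ to $x$. We fix constants $0<c_1<c_2$ and work in the regime
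\begin{equation}\label{eq:order}
\kappa\geq\kappa_0\,,\qquad c_1\leq H/\kappa\leq c_2\,.
\end{equation}

\subsection*{The induced field and the supercurrent}
The earlier bounds in this regime grow like a power of $\kappa$. The elliptic estimates give $\|\h\|_\infty=O(\kappa)$ for a uniform field \cite{FH}. For step fields, \cite[Corollary~1.3]{AK} gives $\|\h\|_2^2=O(\kappa^\tau)$ for every $\tau>3/2$. Our first result removes the growth.

\begin{theorem}\label{thm:bound}{\bf[Size of the induced field]}~

Under Assumption~\ref{assump}, there exist $C,\kappa_0>0$ such that, if \eqref{eq:order} holds, then every minimizer of \eqref{eq:GL} satisfies
$$\|\h\|_{L^\infty(\Omega)}\leq C\,.$$
Moreover, $0\leq\inf_{\phi\in H^1(\Omega)}\GL(\phi,\Fb)-\Es\leq C$.
\end{theorem}

Let $g:[0,\infty)\to[-\frac12,0]$ be the bulk energy of \cite{SS02,FK-cpde}, recalled in Section~\ref{sec:lim}. It is concave, negative on $[0,1)$ and zero on $[1,\infty)$. We write $g'$ for its right derivative, which is non-increasing and is positive on $(0,1)$. The average over a square $Q$ is denoted by $\av{\cdot}$.

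\begin{theorem}\label{thm:law}{\bf[The magnetization law]}~

Under Assumption~\ref{assump}, there exist $C,\kappa_0,\ell_0>0$ such that, if
\begin{itemize}
\item \eqref{eq:order} holds and $(\psi,\Ab)$ is a minimizer of \eqref{eq:GL}\,;
\item $\ell\geq\ell_0$, $x_0\in\Omega$ and $\dist(x_0,\Sigma)\geq\ell^3/\sqrt{\kappa H}$\,;
\item $Q$ is the square of center $x_0$ and side $\ell/\sqrt{\kappa H}$, and $b_0=\frac H\kappa|B_0(x_0)|$\,;
\end{itemize}
then
\begin{equation}\label{eq:law}
g'(b_0+\ell^{-1/2})-C\ell^{-1/4}\leq-2\sgn\big(B_0(x_0)\big)\av{\h}\leq g'(b_0-\ell^{-1/2})+C\ell^{-1/4}\,,
\end{equation}
and
\begin{equation}\label{eq:virial}
\Big|\av{|\psi|^2}+2\frac H\kappa B_0(x_0)\av{\h}+2g(b_0)\Big|\leq C\ell^{-1/4}\,.
\end{equation}
\end{theorem}

The law holds on every such square, down to a fixed multiple of the magnetic length $1/\sqrt{\kappa H}$. It shows that the bound on $\h$ in Theorem~\ref{thm:bound} is optimal whenever the bulk is superconducting. By \eqref{eq:virial}, the magnetization also determines the local density of Cooper pairs, whether or not $g$ is differentiable at $b_0$. This is a local form of the virial theorem of Doria, Gubernatis and Rainer \cite{DGR} for periodic states.

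\begin{corollary}\label{cor:lim}{\bf[Limit of the field and of the current]}~

Suppose that Assumption~\ref{assump} holds, that $H/\kappa\to b>0$ as $\kappa\to\infty$, and that $g$ is differentiable at $b|B_0(x)|$ for almost every $x$. The last condition holds for all $b$ outside a countable set. Let
$$M(x)=-\tfrac12\sgn\big(B_0(x)\big)\,g'\big(b|B_0(x)|\big)\,.$$
Then, for any family of minimizers, $\h\rightharpoonup M$ weakly-$*$ in $L^\infty(\Omega)$, and
\begin{equation}\label{eq:jlim}
\int_\Omega\jb\cdot\xb\,dx\longrightarrow\int_\Omega M\curl\xb\,dx\qquad\big(\xb\in H^1(\Omega;\R^2)\big)\,.
\end{equation}
\end{corollary}

The limit $\lim_{b\to1_-}|g(b)|/(1-b)^2$ exists and is positive \cite{AS,FK-adm}. We write it as $1/(2\beta_{\rm A})$. The identification of the Abrikosov constant $\beta_{\rm A}$ with its value for the triangular lattice is the subject of the recent preprint \cite{DS}, and is not needed here.

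\begin{corollary}\label{cor:Ab}{\bf[Abrikosov's linear law]}~

Let $B_0=1$ and $\kappa^{-1/13}\ll1-H/\kappa\ll1$. Then every minimizer satisfies
$$\frac1{|\Omega|}\int_\Omega H\curl\Ab\,dx-H=-\frac{\kappa-H}{2\beta_{\rm A}\kappa^2}\,\big(1+o(1)\big)\,.$$
\end{corollary}

\subsection*{Discussion of Corollary~\ref{cor:lim}}
Take the step field $B_0=\mathbf 1_{\Omega_1}+a\mathbf 1_{\Omega_2}$ of \cite{AK}, with $a\in[-1,1)\setminus\{0\}$, and suppose that $g$ is differentiable at $b$ and $b|a|$. By Stokes' formula, the right side of \eqref{eq:jlim} is
$$M_1\oint_{\partial\Omega_1}\xb\cdot dx+M_2\oint_{\partial\Omega_2}\xb\cdot dx\,,\qquad M_1=-\tfrac12g'(b)\,,\quad M_2=-\tfrac12\sgn(a)g'(b|a|)\,.$$
The limiting current therefore lives on $\partial\Omega$ and $\Gamma$. Along $\Gamma$, oriented as the boundary of $\Omega_1$, its intensity is
$$I=\tfrac12\big(\sgn(a)\,g'(b|a|)-g'(b)\big)\,.$$
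It depends neither on the geometry nor on the arrangement of the vortices near the step. In particular:
\begin{enumerate}
\item If $a=-1$ and $b<1$, then $I=-g'(b)\neq0$, twice the boundary current in absolute value. The bulk distribution of $|\psi|^4$ does not detect this step.
\item If $1\leq b<1/|a|$, only the bulk of $\Omega_2$ is superconducting, and $I=\frac12\sgn(a)g'(b|a|)\neq0$.
\item If $b\geq1/|a|$, all the net currents vanish, although superconductivity may persist along $\partial\Omega$ and $\Gamma$ (cf. \cite{AKP}).
\end{enumerate}
Equalities between edge currents and bulk magnetization are known for non-interacting quantum gases at positive temperature \cite{MMP,CMT}. Here we obtain one for the ground states of a nonlinear model.

We do not prove that $g$ is differentiable everywhere. At a corner of $g$, \eqref{eq:law} only confines the limit between the two one-sided derivatives. Applied fields that vanish somewhere are not covered.

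\subsection*{Three-dimensional samples}
Let $\Omega\subset\R^3$ be a bounded, simply connected, smooth domain with outer normal $\nu$. Put $\eb=(0,0,1)$ and $\Fb=\frac12(-x_2,x_1,0)$. The three-dimensional functional is \eqref{eq:GL} with its last integral replaced by $\int_{\R^3}|\curl\Ab-\eb|^2dx$. It is minimized over $\psi\in H^1(\Omega;\C)$ and divergence free $\Ab$ with $\Ab-\Fb\in L^6(\R^3)$ and $\nabla(\Ab-\Fb)\in L^2(\R^3)$.

\begin{theorem}\label{thm:3D}{\bf[Surface currents in three dimensions]}~

Suppose that $\{x\in\partial\Omega:\nu(x)\cdot\eb=0\}$ has zero area, that $H/\kappa\to b>0$ as $\kappa\to\infty$, and that $g$ is differentiable at $b$. Then, for any family of minimizers and every $\xb\in C^\infty(\R^3;\R^3)$,
$$\int_\Omega\jb\cdot\xb\,dx\longrightarrow-\frac12g'(b)\int_\Omega\eb\cdot\curl\xb\,dx\,.$$
\end{theorem}

The limit is the surface current of a body with uniform magnetization $-\frac12g'(b)\eb$. The geometric condition holds for all strictly convex bodies. It excludes long cylinders parallel to the field, which the two-dimensional model describes.

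\subsection*{Notation}~
\begin{itemize}
\item Constants $C,c,\kappa_0,\ell_0$ depend only on $\Omega,B_0,c_1,c_2$, unless stated otherwise.
\item $\nabla_\gb=\nabla-i\gb$, $W(v)=-|v|^2+\frac12|v|^4$, $Jy=(-y_2,y_1)$ and $\Ab_0(y)=\frac12Jy$.
\item $Q_R=(-R/2,R/2)^2$, and $D(y,r)$ is the disc of center $y$ and radius $r$.
\item $\Psi^*\gb=(D\Psi)^T\,\gb\circ\Psi$ is the pull-back of a potential $\gb$ by a map $\Psi$.
\end{itemize}

\subsection*{On the proofs and the organization of the paper}
Formally, $M$ is found by differentiating the energy with respect to the applied field. The usual concavity argument would require the energy up to $o(1)$. This is out of reach, since the boundary terms are of order $\kappa$. Instead, we insert a flux $t$ through a square of side $\ell$, in magnetic length units, and estimate the change of energy in two ways.
\begin{itemize}
\item For the upper bound, we displace the whole configuration, so that its vortices screen the new flux up to thin layers around $\Sigma$. The first order term is $-2t\av{\h}$, and the error is $O(\ell)$ for $|t|$ of order $\ell^{5/4}$.
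\item For the lower bound, we take $t\in2\pi\mathbb Z$. The flux is then invisible outside the square, and the unknown boundary energy cancels exactly. The error is again $O(\ell)$.
\end{itemize}
Since $|t|\gg\ell$, the comparison identifies $\av{\h}$. Several tools are borrowed. Local replacement is used as in \cite{ACO}, transport as in the study of Coulomb gases \cite{LS}, and the stress-energy tensor as in \cite{SS-b}. The concavity argument in Lemma~\ref{lem:local} is that of \cite{HK}.

Section~\ref{sec:lim} recalls the bulk energy and Section~\ref{sec:apriori} contains the a priori estimates. The two energy bounds are proved in Sections~\ref{sec:ub} and~\ref{sec:lb}, and combined in Section~\ref{sec:proof}. Section~\ref{sec:3D} proves Theorem~\ref{thm:3D} by a separate argument. Two appendices contain a gauge formula and an elliptic estimate.

\section{The limiting energies}\label{sec:lim}

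Let $m(b,R)$ and $m_0(b,R)$ be the infima of $\int_{Q_R}\big(b|\nabla_{\Ab_0}v|^2+W(v)\big)dy$ over $H^1(Q_R)$ and $H^1_0(Q_R)$. The following is taken from \cite{SS02,FK-cpde,At}, as collected in \cite[Theorem~2.1]{AK}.

\begin{theorem}\label{thm:g}
The limit $g(b)=\lim_{R\to\infty}m_0(b,R)/R^2$ is continuous, concave and non-decreasing in $b\geq0$. It vanishes for $b\geq1$, and $c(1-b)^2\leq-g(b)\leq\frac12(1-b)^2$ for $b\leq1$. There are universal constants $C,R_0$ such that
$$m(b,R)\geq g(b)R^2-CR\,,\qquad m_0(b,R)\leq g(b)R^2+CR\qquad(b\geq0,\ R\geq R_0)\,.$$
\end{theorem}

The last two bounds are stated there for $b\leq1$. They extend to $b>1$ because $m(b,R)\geq m(1,R)$ and $m_0(b,R)\leq0$. We need them for a field that is only close to a constant.

\begin{lemma}\label{lem:square}
Given $C_0\geq1$, there exist $C,\ell_0$ with the following property. Let $\ell\geq\ell_0$, let $|\beta|,\mu\in[C_0^{-1},C_0]$, and let $\gb\in C^1(\overline{Q_\ell};\R^2)$ satisfy $|\curl\gb-\beta|\leq C_0\ell^{-2}$. Put $\mathcal I(v)=\int_{Q_\ell}\big(|\nabla_\gb v|^2+\mu W(v)\big)dy$. Then:
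\begin{enumerate}
\item $\mathcal I(v)\geq\mu g(|\beta|/\mu)\ell^2-C\ell$ for every $v\in H^1(Q_\ell)$ with $|v|\leq1$\,;
\item $\mathcal I(w)\leq\mu g(|\beta|/\mu)\ell^2+C\ell$ for some $w\in H^1_0(Q_\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal I_0$ be the functional with $\gb=\beta\Ab_0$. After a dilation, and a complex conjugation if $\beta<0$, its two infima become $b^{-1}m(b,R)$ and $b^{-1}m_0(b,R)$, with $b=|\beta|/\mu$ and $R=\ell|\beta|^{1/2}$. So Theorem~\ref{thm:g} gives both statements for $\mathcal I_0$. By truncation, we may take $|w|\leq1$.

By Lemma~\ref{lem:gauge} with $q=-1$, after a change of gauge we have $|\gb-\beta\Ab_0|\leq C/\ell$. For $|v|\leq1$, it follows that
$$\big||\nabla_\gb v|^2-|\nabla_{\beta\Ab_0}v|^2\big|\leq\ell^{-1}|\nabla_{\beta\Ab_0}v|^2+C\ell^{-1}.$$
Since $W\geq-\frac12$, we get $(1-\ell^{-1})\mathcal I_0(v)-C\ell\leq\mathcal I(v)\leq(1+\ell^{-1})\mathcal I_0(v)+C\ell$, and the lemma follows.
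\end{proof}

\section{A Priori Estimates}\label{sec:apriori}

Until the end of Section~\ref{sec:proof}, Assumption~\ref{assump} and \eqref{eq:order} hold, and $(\psi,\Ab)$ is a minimizer of \eqref{eq:GL}. We pass to magnetic length units by setting
$$L=\sqrt{\kappa H}\,,\quad\lambda=\kappa/H\,,\quad U=L\Omega\,,\quad u(y)=\psi(y/L)\,,\quad\fb(y)=L\Ab(y/L)\,,\quad h(y)=\h(y/L)\,.$$
We also write $B=\curl\fb=B_0(\cdot/L)+L^{-2}h$ and $j={\rm Im}(\overline u\,\nabla_\fb u)$. For $D\subset U$, let
$$\G_\gb(v;D)=\int_D\big(|\nabla_\gb v|^2+\lambda W(v)\big)dy\,.$$
Keeping $\Ab$ fixed in \eqref{eq:GL}, we see that
\begin{equation}\label{eq:min}
\G_\fb(u;U)\leq\G_\fb(v;U)\qquad\big(v\in H^1(U;\C)\big)\,.
\end{equation}
In particular,
\begin{equation}\label{eq:Euler}
-\nabla_\fb^2u=\lambda(1-|u|^2)u\ \text{ in }U\,,\qquad\nu\cdot\nabla_\fb u=0\ \text{ on }\partial U\,.
\end{equation}
The identity \eqref{eq:Amp} holds on $U$ with $(j,h)$ in place of $(\jb,\h)$.

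\begin{proposition}\label{prop:apriori}
For $\kappa_0$ large enough, $|u|\leq1$ and $|\nabla_\fb u|+|\nabla h|\leq C$ in $U$. Moreover, in $U\setminus L\Gamma$, the potential $\fb$ is $C^1$ and
\begin{equation}\label{eq:B}
|B-B_0(\cdot/L)|\leq C/L\,,\qquad c\leq|B|\leq C\,,\qquad|\nabla B|\leq C/L\,.
\end{equation}
\end{proposition}

\begin{proof}
The bound $|u|\leq1$ is the maximum principle \cite[Proposition~10.3.1]{FH}. From $\GL(\psi,\Ab)\leq\GL(0,\Fb)=0$ we get $\|\nabla\h\|_{L^2(\Omega)}\leq\|(\nabla-i\kappa H\Ab)\psi\|_{L^2(\Omega)}\leq C\kappa$. Hence $\|\h\|_{L^4(\Omega)}\leq C\kappa$ and $\|L^{-2}h\|_{L^4(U)}\leq C$. Lemma~\ref{lem:ell} now gives $|\nabla_\fb u|\leq C$.

Therefore $|\nabla h|=|j|\leq C$, and $|h|\leq CL$ because $h$ vanishes on $\partial U$. This proves \eqref{eq:B}. Finally, $\fb$ is $C^1$ away from $L\Gamma$, since it is divergence free and its curl is locally Lipschitz there.
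\end{proof}

The set $\Sigma$ is a finite union of Lipschitz graphs. Hence, with $C$ independent of $L$,
\begin{equation}\label{eq:thin}
\big|\{z\in D(y,r):\dist(z,L\Sigma)\leq s\}\big|\leq Crs\qquad(y\in\R^2,\ 0<s\leq r)\,.
\end{equation}

We call a square $Q$ of side $\ell\geq\ell_0$ \emph{admissible} if its center $Lx_0$ lies in $U$, at distance at least $\ell^3$ from $L\Sigma$. When working with such a square, we move the origin to its center and put
$$\beta=B_0(x_0)\,,\qquad b_0=|\beta|/\lambda\,.$$
Then $\ell^3\leq CL$ and $|y|\leq CL$ in $U$. By \eqref{eq:B}, $|B-\beta|\leq C\ell^{-2}$ in $Q$. We associate with $Q$ the Lipschitz functions
\begin{equation}\label{eq:k}
N(y)=\max(\ell,2|y_1|,2|y_2|)\,,\qquad\kb(y)=\frac{Jy}{2N(y)^2}\,.
\end{equation}
The formula $\curl(\phi\,Jy)=2\phi+y\cdot\nabla\phi$ gives $\curl\kb=\ell^{-2}\mathbf 1_Q$. So $t\kb$ carries a flux $t$, spread evenly over $Q$.

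\section{Energy Upper Bound}\label{sec:ub}

\begin{proposition}\label{prop:ub}
Let $Q$ be admissible and $|t|\leq2\ell^{5/4}$. There exists $v\in H^1(U;\C)$ such that
\begin{equation}\label{eq:v}
|v|\leq1\,,\qquad|\nabla_{\fb+t\kb}v|\leq C\,,\qquad\big|\av{W(v)}-\av{W(u)}\big|\leq C\ell^{-3/4}\,,
\end{equation}
and
\begin{equation}\label{eq:ub}
\G_{\fb+t\kb}(v;U)\leq\G_\fb(u;U)-2t\av h+C\ell+C\ell^{1/2}\|h\|_\infty\,.
\end{equation}
\end{proposition}

\begin{proof}~

{\bf Step 1.} (The displacement.)

Let $\mathcal L=\{y\in U:\dist(y,L\Sigma)\leq2\}$. We have $N\geq\ell^3$ on $\mathcal L$. Summing \eqref{eq:thin} over dyadic annuli gives the first of the bounds
\begin{equation}\label{eq:N}
\int_{\mathcal L}N^{-2}\leq C\ell^{-3}\,,\qquad\int_UN^{-2}\leq C\ln L\,,\qquad\int_UN^{-4}\leq C\ell^{-2}\,,\qquad\int_UN^{-6}\leq C\ell^{-4}\,,
\end{equation}
and the others are immediate. Put $\eta=\min\big(1,(\dist(\cdot,L\Sigma)-1)_+\big)$ and
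$$q=-\frac{t\eta}{2BN^2}\ \text{ in }U\,,\qquad q=0\ \text{ outside }U\,,\qquad Y(y)=q(y)y\,,\qquad\Psi={\rm id}+Y\,.$$
This choice is made so that
\begin{equation}\label{eq:screen}
Bq\,Jy=-t\eta\kb\,.
\end{equation}
By \eqref{eq:B}, $q$ is Lipschitz, with compact support in $U\setminus L\Gamma$, and
\begin{equation}\label{eq:q}
|q|\leq C|t|N^{-2}\,,\qquad|y||\nabla q|+|DY|\leq C|t|\big(N^{-2}+N^{-1}\mathbf 1_{\mathcal L}\big)\,.
\end{equation}
Thus $|q|+|DY|\leq C\ell^{-3/4}\leq\frac12$ for $\ell_0$ large, and $\Psi$ is a bi-Lipschitz map of $U$ onto itself. Since $|Y(y)|\leq\frac12\dist(y,L\Sigma)$, the segment from $y\notin L\Sigma$ to $\Psi(y)$ does not meet $L\Sigma$.

Let $\chi=\ell^{-2}\mathbf 1_{\Psi^{-1}(Q)}\det D\Psi$. As $|Y|\leq C|t|/\ell$, the symmetric difference of $Q$ and $\Psi^{-1}(Q)$ has area at most $C|t|$. Consequently,
\begin{equation}\label{eq:chi}
\|\chi-\ell^{-2}\mathbf 1_Q\|_{L^1}\leq C\ell^{-3/4}\,.
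\end{equation}

{\bf Step 2.} (The trial state.)

Let $\theta$ be the function given by Lemma~\ref{lem:gauge} for $\gb=\fb$ on $U\setminus L\Gamma$. It is Lipschitz and vanishes near $L\Sigma$. Define $v$ by $v\circ\Psi=e^{i\theta}u$. By the chain rule and that lemma,
\begin{equation}\label{eq:chain}
(D\Psi)^T(\nabla_{\fb+t\kb}v)\circ\Psi=e^{i\theta}(\nabla_\fb u-i\mb u)\,,\qquad\mb=Jy\int_1^{1+q}sB(sy)\,ds+t\Psi^*\kb\,.
\end{equation}
Using \eqref{eq:B} along the segment, we write
\begin{equation}\label{eq:m}
\mb=Bq\,Jy+\tfrac12Bq^2Jy+r\,Jy+t\Psi^*\kb\,,\qquad|r|\leq Cq^2|y|/L\,.
\end{equation}
The field $\Psi^*\kb=\frac12(1+q)^2(N\circ\Psi)^{-2}Jy$ is Lipschitz, and its curl is $\chi$. The ratio $(N\circ\Psi)/N$ lies between $1$ and $1+q$, so $|\Psi^*\kb-\kb|\leq C|q|/N$. With \eqref{eq:screen} and \eqref{eq:q}, this gives
$$|\mb|\leq C|t|N^{-1}\mathbf 1_{\mathcal L}+Ct^2N^{-3}\leq C\,.$$
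The first two bounds in \eqref{eq:v} follow. The third follows from $\av{W(v)}=\int\chi W(u)$ and \eqref{eq:chi}. Furthermore, by \eqref{eq:N} and \eqref{eq:q},
\begin{equation}\label{eq:quad}
\int_U\big(|DY|^2+|\mb|^2\big)dy\leq C\big(t^2\ell^{-2}+t^4\ell^{-4}\big)\leq C\ell\,.
\end{equation}

{\bf Step 3.} (Expansion of the energy.)

By \eqref{eq:chain} and a change of variables,
$$\G_{\fb+t\kb}(v;U)=\int_U\Big(\big|(D\Psi)^{-T}(\nabla_\fb u-i\mb u)\big|^2+\lambda W(u)\Big)\det D\Psi\,dy\,.$$
Since $u$ and $\nabla_\fb u$ are bounded, a Taylor expansion in $(DY,\mb)$ yields
\begin{equation}\label{eq:taylor}
\G_{\fb+t\kb}(v;U)=\G_\fb(u;U)+\Lambda(Y)-2\int_Uj\cdot\mb\,dy+O\Big(\int_U\big(|DY|^2+|\mb|^2\big)dy\Big)\,,
\end{equation}
where
$$\Lambda(Y)=\int_U\Big(\big(|\nabla_\fb u|^2+\lambda W(u)\big)\Div Y-2{\rm Re}\big(\overline{\nabla_\fb u}\cdot(DY)^T\nabla_\fb u\big)\Big)dy\,.$$
To compute $\Lambda(Y)$, repeat the construction with $q$ replaced by $\varepsilon q$ and without the potential $t\kb$. Then $\mb=\varepsilon Bq\,Jy+O(\varepsilon^2)$, and \eqref{eq:min} and \eqref{eq:taylor} give
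$$0\leq\varepsilon\Lambda(Y)-2\varepsilon\int_UBq\,j\cdot Jy\,dy+O(\varepsilon^2)$$
for small $\varepsilon$ of either sign. Hence $\Lambda(Y)=2\int_UBq\,j\cdot Jy\,dy$. Going back to \eqref{eq:taylor} and using \eqref{eq:quad}, we obtain
\begin{equation}\label{eq:lin}
\G_{\fb+t\kb}(v;U)\leq\G_\fb(u;U)-2\int_Uj\cdot(\mb-Bq\,Jy)\,dy+C\ell\,.
\end{equation}

{\bf Step 4.} (The linear term.)

By \eqref{eq:m} and Amp\`ere's law \eqref{eq:Amp},
$$\int_Uj\cdot(\mb-Bq\,Jy)=t\int_Uh\chi+\frac12\int_Uh\,\curl(Bq^2Jy)+\int_Ur\,j\cdot Jy\,.$$
By \eqref{eq:chi}, the first term differs from $t\av h$ by at most $C\ell^{1/2}\|h\|_\infty$. By \eqref{eq:B} and \eqref{eq:q},
$$|\curl(Bq^2Jy)|\leq Ct^2\big(N^{-4}+N^{-3}\mathbf 1_{\mathcal L}\big)\,,$$
so the second term is at most $Ct^2\ell^{-2}\|h\|_\infty\leq C\ell^{1/2}\|h\|_\infty$ in absolute value. Since $|j|\leq C$ and $\ell^3\leq CL$, the third is bounded by
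$$Ct^2L^{-1}\int_UN^{-2}\leq Ct^2L^{-1}\ln L\leq Ct^2\ell^{-2}\leq C\ell^{1/2}\,.$$
Inserting these bounds in \eqref{eq:lin} proves \eqref{eq:ub}.
\end{proof}

\section{Energy Lower Bound}\label{sec:lb}

\begin{proposition}\label{prop:lb}
Let $Q$ be admissible, $t\in2\pi\mathbb Z$ and $|t|\leq2\ell^{5/4}$. Let $v\in H^1(U;\C)$ satisfy $|v|\leq1$ and $|\nabla_{\fb+t\kb}v|\leq C_0$. Then, with $C$ depending also on $C_0$,
\begin{equation}\label{eq:replace}
\G_\fb(u;U)\leq\G_{\fb+t\kb}(v;U\setminus Q)+\lambda g(b_0)\ell^2+C\ell\,,
\end{equation}
and
\begin{equation}\label{eq:lb}
\G_{\fb+t\kb}(v;U)\geq\G_\fb(u;U)+\frac{t\lambda}\beta\Big(g(b_0)-\av{W(v)}\Big)-C\ell\,.
\end{equation}
\end{proposition}

\begin{proof}
Outside $Q$, the field $t\kb$ is curl free and its circulation belongs to $2\pi\mathbb Z$. So there is a single-valued function $\omega$ on $\R^2\setminus Q$ with $|\omega|=1$ and $\nabla\omega=-it\kb\,\omega$. Let $\zeta=\min(1,\dist(\cdot,Q))$, and let $w\in H^1_0(Q)$ be given by Lemma~\ref{lem:square}(2) with $\gb=\fb$ and $\mu=\lambda$.

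The function equal to $w$ in $Q$ and to $\zeta\omega v$ in $U\setminus Q$ belongs to $H^1(U)$. Outside $Q$ we have $|\nabla_\fb(\zeta\omega v)|=|\nabla_{\fb+t\kb}(\zeta v)|$. The cut-off $\zeta$ changes the energy density by a bounded amount, on a set of area at most $C\ell$. Thus \eqref{eq:min} gives \eqref{eq:replace}.

Put $\sigma=t/(\beta\ell^2)$, so that $|\sigma|\leq\frac12$. In $Q$, the curl of $\fb+t\kb$ is $(1+\sigma)\beta+O(\ell^{-2})$. We apply Lemma~\ref{lem:square}(1) with $\mu=(1+\sigma)\lambda$, a choice that leaves the argument of $g$ equal to $b_0$. This gives
$$\G_{\fb+t\kb}(v;Q)+\sigma\lambda\ell^2\av{W(v)}\geq(1+\sigma)\lambda g(b_0)\ell^2-C\ell\,.$$
Together with \eqref{eq:replace}, this is \eqref{eq:lb}.
\end{proof}

The case $t=0$ describes the local energy of $u$.

\begin{lemma}\label{lem:local}
Let $Q$ be admissible and $K=\av{|\nabla_\fb u|^2}$. Then
\begin{gather}
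K+\lambda\av{W(u)}=\lambda g(b_0)+O(\ell^{-1})\,,\label{eq:e}\\
\av{|u|^2}=\lambda^{-1}K-2g(b_0)+O(\ell^{-1})\,,\label{eq:rho}\\
g'(b_0+\ell^{-1/2})-C\ell^{-1/2}\leq K/|\beta|\leq g'(b_0-\ell^{-1/2})+C\ell^{-1/2}\,.\label{eq:K}
\end{gather}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:square}(1) and \eqref{eq:replace}, with $t=0$ and $v=u$, give \eqref{eq:e}. Next, multiply \eqref{eq:Euler} by $\overline u$ and integrate over $Q$. The boundary term is $O(\ell)$, so $K=\lambda\av{|u|^2-|u|^4}+O(\ell^{-1})$. Eliminating $\av{|u|^4}$ between this and \eqref{eq:e} gives \eqref{eq:rho}.

Finally, let $\delta=\pm\ell^{-1/2}$. Lemma~\ref{lem:square}(1) with $\mu=|\beta|/(b_0+\delta)$ reads
$$(b_0+\delta)K/|\beta|+\av{W(u)}\geq g(b_0+\delta)-C\ell^{-1}\,.$$
Subtracting \eqref{eq:e} divided by $\lambda$, we get $\delta K/|\beta|\geq g(b_0+\delta)-g(b_0)-C\ell^{-1}$. Now \eqref{eq:K} follows from the concavity of $g$.
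\end{proof}

\section{Proof of the main theorems: Induced field and supercurrent}\label{sec:proof}

Let $Q$ be admissible, and take $t\in2\pi\mathbb Z$ with $\ell^{5/4}\leq|t|\leq2\ell^{5/4}$. Apply Proposition~\ref{prop:lb} to the function $v$ of Proposition~\ref{prop:ub}. By \eqref{eq:v} and \eqref{eq:e}, the middle term on the right of \eqref{eq:lb} equals $tK/\beta+O(\ell^{1/2})$. Comparing with \eqref{eq:ub}, we find
$$\frac t\beta\big(2\beta\av h+K\big)\leq C\ell+C\ell^{1/2}\|h\|_\infty\,.$$
Both signs of $t$ are allowed. Therefore
\begin{equation}\label{eq:key}
\big|2\beta\av h+K\big|\leq C\ell^{-1/4}+C\ell^{-3/4}\|h\|_\infty\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Since $K\leq C$ and $|\beta|\geq c$, \eqref{eq:key} lets us fix a constant $\ell_1\geq\ell_0$ such that
$$|\av h|\leq C+\tfrac12\|h\|_\infty$$
for all admissible squares of side $\ell_1$. Extend $h$ by zero. It is then Lipschitz on $\R^2$, with constant $C$.

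Let $y\in U$. By \eqref{eq:thin}, there is a point $z$ with $|z-y|\leq C\ell_1^3$ and $\dist(z,L\Sigma)\geq\ell_1^3$. Either $z\notin U$ and $h(z)=0$, or $z$ is the center of an admissible square of side $\ell_1$. In both cases,
$$|h(y)|\leq C\ell_1^3+\tfrac12\|h\|_\infty\,.$$
Taking the supremum over $y$ gives $\|h\|_\infty\leq C$.

For the second statement, let $\ab=\kappa H(\Ab-\Fb)$. The $\curl$-$\Div$ estimate \cite[Proposition~D.2.1]{FH} gives $\|\ab\|_2\leq C\|\h\|_2$, and \eqref{eq:Amp} gives $\int\jb\cdot\ab=\|\h\|_2^2$. Expanding the kinetic energy, we get
$$\GL(\psi,\Fb)=\GL(\psi,\Ab)+\|\h\|_2^2+\|\ab\psi\|_2^2\leq\Es+C\,.$$
The lower bound holds by the definition of $\Es$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
By Theorem~\ref{thm:bound} and \eqref{eq:key}, $K=-2\beta\av h+O(\ell^{-1/4})$. Inserting this in \eqref{eq:K} and \eqref{eq:rho} gives \eqref{eq:law} and \eqref{eq:virial}.
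\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lim}]
The function $g$ has at most countably many corners, and $|B_0|$ takes at most countably many values on sets of positive measure. The condition on $b$ can fail only at a quotient of two such numbers.

By Theorem~\ref{thm:bound}, $\h$ has weak-$*$ limit points. Let $\h_\infty$ be one of them. Fix $\ell\geq\ell_0$, cover the support of a non-negative $\phi\in C_c(\Omega\setminus\Gamma)$ by a grid of squares of side $\ell/L$, and apply \eqref{eq:law} in each. Letting $\kappa\to\infty$ and varying $\phi$, we obtain almost everywhere
$$g'(b|B_0|+2\ell^{-1/2})-C\ell^{-1/4}\leq-2\sgn(B_0)\h_\infty\leq g'(b|B_0|-2\ell^{-1/2})+C\ell^{-1/4}\,.$$
Letting $\ell\to\infty$ gives $\h_\infty=M$. Then \eqref{eq:jlim} follows from \eqref{eq:Amp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Ab}]
Take $\ell=\kappa^{4/13}$. Disjoint squares as in Theorem~\ref{thm:law} cover $\Omega$ up to an area $O(\kappa^{-1/13})$. Since $\h$ is bounded,
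$$g'\Big(\frac H\kappa+\kappa^{-2/13}\Big)-C\kappa^{-1/13}\leq-\frac2{|\Omega|}\int_\Omega\h\,dx\leq g'\Big(\frac H\kappa-\kappa^{-2/13}\Big)+C\kappa^{-1/13}\,.$$
By concavity, the relation $g(b)\sim-(1-b)^2/(2\beta_{\rm A})$ as $b\to1_-$ implies $g'(b)\sim(1-b)/\beta_{\rm A}$. It remains to recall that $H\curl\Ab-H=\h/\kappa$.
\end{proof}

\section{Three dimensions and proof of Theorem~\ref{thm:3D}}\label{sec:3D}

We use two known facts about minimizers when $H/\kappa\to b>0$ (see \cite{FK-cpde} and \cite[Chapter~12]{FH}). The minimal energy is $g(b)|\Omega|\kappa^2+o(\kappa^2)$, and
$$|\psi|\leq1\,,\qquad|(\nabla-i\kappa H\Ab)\psi|\leq C\kappa\qquad\text{in }\overline\Omega\,.$$
Put $D_k=\partial_k-i\kappa HA_k$, $\ab=\kappa H(\Ab-\Fb)$, $\h=\curl\ab$ and
$$T_{kl}=\kappa^{-2}{\rm Re}\big(D_k\psi\,\overline{D_l\psi}\big)\,,\qquad e=\tr T+W(\psi)\,.$$
Both $T$ and $e$ are bounded on $\overline\Omega$, uniformly in $\kappa$.

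\begin{lemma}\label{lem:T}
Weakly-$*$ in $L^\infty(\Omega)$, $e\rightharpoonup g(b)$ and $T\rightharpoonup\frac12bg'(b)\,{\rm diag}(1,1,0)$. Moreover, $\|\h\|_{L^2(\R^3)}=o(\kappa)$.
\end{lemma}

\begin{proof}
The second Ginzburg-Landau equation is $-\Delta\ab=\jb\mathbf 1_\Omega$. Hence $\|D^2\ab\|_2\leq C\kappa$, and the Sobolev and Morrey inequalities give $|\ab(x)-\ab(x')|\leq C\kappa|x-x'|^{1/2}$.

Let $P$ be a positive definite symmetric $3\times3$ matrix, and let $P'=(P_{kl}-P_{k3}P_{l3}/P_{33})_{k,l\leq2}$. We claim that, for every open set $O\subset\Omega$,
\begin{equation}\label{eq:aniso}
\liminf_{\kappa\to\infty}\int_O\big(\tr(PT)+W(\psi)\big)dx\geq|O|\,g\big(b\sqrt{\det P'}\,\big)\,.
\end{equation}
Completing the square shows that $\tr(PT)\geq\sum_{k,l\leq2}P'_{kl}T_{kl}$. In each horizontal plane, set $(x_1,x_2)=(P')^{1/2}z$. The last sum becomes $\kappa^{-2}$ times the usual planar kinetic energy density, and the applied field is multiplied by $\sqrt{\det P'}$.

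Tile the $z$-plane by squares of side $\kappa^{-1/2}$. On each square that corresponds to a subset of $O$, replace $\ab$ by its value at the center, which can be gauged away. This changes the integrand by $O(\kappa^{-1/4})$. By Theorem~\ref{thm:g}, the average over the square is then at least $g\big(\frac H\kappa\sqrt{\det P'}\big)-o(1)$, uniformly. The part of $O$ that is not covered has volume $o(1)$. This proves \eqref{eq:aniso}.

Now let $O\subset\Omega$ be a cube. Apply \eqref{eq:aniso} with $P=I$ to $O$ and to $\Omega\setminus\overline O$, and compare with the minimal energy. We get $\int_Oe\to g(b)|O|$ and $\|\h\|_2=o(\kappa)$.

Next take $P=I+sS$, with $S$ symmetric and $s$ small. Then $\sqrt{\det P'}=1+\frac s2(S_{11}+S_{22})+O(s^2)$. By \eqref{eq:aniso}, any weak-$*$ limit point $T_\infty$ of $T$ satisfies
$$s\int_O\tr(ST_\infty)\,dx\geq\frac s2\,bg'(b)(S_{11}+S_{22})|O|+o(s)\,.$$
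As $s$ has either sign, and $S$ and $O$ are arbitrary, this identifies $T_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3D}]
We have $\sum_lD_l^2\psi=\kappa^2(|\psi|^2-1)\psi$ and $[D_l,D_k]=-i\kappa H(\partial_lA_k-\partial_kA_l)$. Differentiating $T$ and $e$, we obtain the balance of forces
$$\Div(2T-eI)=2\kappa^{-2}\,\jb\times(\kappa H\eb+\h)\,.$$
The boundary condition gives $T\nu=0$ on $\partial\Omega$. Multiply by a smooth vector field $X$ and integrate by parts. The term containing $\h$ tends to zero, since $\|\jb\|_2\|\h\|_2=o(\kappa^2)$. By Lemma~\ref{lem:T} and the divergence theorem,
\begin{equation}\label{eq:force}
\frac{2H}\kappa\int_\Omega\jb\cdot(\eb\times X)\,dx=-bg'(b)\int_\Omega(\partial_1X_1+\partial_2X_2)\,dx+\int_{\partial\Omega}\big(g(b)-e\big)X\cdot\nu\,dS+o(1)\,.
\end{equation}
The choice $X=\phi\,\eb$ gives $\int_{\partial\Omega}(g(b)-e)\,\phi\,(\nu\cdot\eb)\,dS\to0$ for all smooth $\phi$. Since $e$ is bounded on $\partial\Omega$ and $\nu\cdot\eb\neq0$ almost everywhere, $e\rightharpoonup g(b)$ weakly-$*$ in $L^\infty(\partial\Omega)$. So the boundary term in \eqref{eq:force} tends to zero for every $X$.

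For $\xb=\eb\times X$ we have $\eb\cdot\curl\xb=\partial_1X_1+\partial_2X_2$. Thus \eqref{eq:force} proves the theorem when $\xi_3=0$. In general, subtract from $\xb$ the gradient of $\int_0^{x_3}\xi_3(x_1,x_2,s)\,ds$. This changes neither side, because $\jb$ is divergence free and tangent to $\partial\Omega$.
\end{proof}

\appendix

\section{Gauge transformation}

\begin{lemma}\label{lem:gauge}
Let $O\subset\R^2$ be open, $\gb\in C^1(O;\R^2)$, $q$ Lipschitz and $\Psi(y)=(1+q(y))y$. Suppose that, for each $y\in O$, the segment from $y$ to $\Psi(y)$ lies in $O$. Put $\theta(y)=\int_1^{1+q(y)}\gb(sy)\cdot y\,ds$. Then, almost everywhere in $O$,
$$\Psi^*\gb=\gb+\nabla\theta+Jy\int_1^{1+q}s\,(\curl\gb)(sy)\,ds\,.$$
\end{lemma}

\begin{proof}
Since $D\gb-(D\gb)^T=(\curl\gb)J$, we have
$$\nabla_y\big(\gb(sy)\cdot y\big)=\frac d{ds}\big(s\gb(sy)\big)-s(\curl\gb)(sy)Jy\,.$$
Therefore
$$\nabla\theta=\big(\gb(\Psi)\cdot y\big)\nabla q+(1+q)\gb(\Psi)-\gb-Jy\int_1^{1+q}s\,(\curl\gb)(sy)\,ds\,.$$
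The first two terms on the right add up to $\Psi^*\gb$.
\end{proof}

\section{Elliptic estimate}

\begin{lemma}\label{lem:ell}
Let $\Omega$ be as in Assumption~\ref{assump}, $L\geq1$, $U=L\Omega$ and $0<\lambda\leq C_0$. Let $\fb\in H^1(U;\R^2)$ satisfy $\|\curl\fb\|_{L^4(U\cap D(y,4))}\leq C_0$ for all $y$. If $u\in H^1(U)$ is a weak solution of \eqref{eq:Euler} with $|u|\leq1$, then $|\nabla_\fb u|\leq C$, where $C$ depends only on $\Omega$ and $C_0$.
\end{lemma}

\begin{proof}
Fix $y\in U$ and write $U_r=U\cap D(y,r)$. Let $\gb$ be the Biot-Savart potential of $\mathbf 1_{U_4}\curl\fb$. It is divergence free and bounded in $W^{1,4}(D(y,4))$, hence in $L^\infty$. The components of $U_4$ are simply connected, so after a change of gauge $\fb=\gb$ in $U_4$. Then
$$\Delta u=2i\gb\cdot\nabla u+|\gb|^2u+\lambda(|u|^2-1)u\ \text{ in }U_4\,,\qquad\partial_\nu u=i(\gb\cdot\nu)u\ \text{ on }\partial U\cap D(y,4)\,.$$
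Testing with $\overline u$ times a squared cut-off bounds $u$ in $H^1(U_3)$. The local estimates for the Neumann problem then bound $u$ in $H^2(U_2)$, and next in $W^{2,4}(U_1)$. Their constants are uniform, because $\partial U$ is a fixed $C^4$ curve dilated by $L\geq1$. The Sobolev embedding now bounds $\nabla u$, and hence $\nabla_\gb u$, near $y$.
\end{proof}

\end{document}
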